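\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\ir}{{\rm i}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dz}[1]{\|#1\|_{\Z}}
\newcommand{\lap}{\lessapprox}
\newcommand{\gap}{\gtrapprox}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Reducibility of quasiperiodically forced 1-d Schr\"odinger equations with subquadratic potential}
\author{Claude}
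\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a particle on the line, confined by a potential growing like $|x|^a$ with $0<a<2$ and forced by a decaying potential which is quasiperiodic in time. For every such $a$ and any number of frequencies we prove reducibility for small forcing and most frequency vectors, although the spectral gaps shrink to zero. For periodic forcing no smallness is needed. Earlier reducibility results on the line require $a\geq2$.
\end{abstract}

\section{Introduction}

This paper is concerned with the equation
\begin{align}
\label{schro}
\ir\dot\psi&=H(\omega t)\psi\ ,\qquad x\in\R\ ,\quad \omega\in\R^n\ ,\\
H(\phi)&:=H_0+\epsilon W(x,\phi)\ ,\qquad H_0:=-\partial_{xx}+V(x)\ ,\quad \phi\in\T^n\ ,
\end{align}
where $V(x)\simeq|x|^a$ at infinity and $0<a<2$. The basic example is $V=|x|$. We show that a unitary change of variables, quasiperiodic in time, turns \eqref{schro} into a diagonal autonomous equation. In particular the Floquet spectrum is pure point, and the particle absorbs only a bounded amount of energy from the forcing.

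The eigenvalues of $H_0$ behave like $j^{2a/(a+2)}$. Thus the gaps grow if $a>2$, stay of order one if $a=2$, and shrink to zero if $a<2$. In the last case the classical period diverges with the energy, so every forcing frequency is in resonance with infinitely many classical orbits. The question is whether the quantum system is nevertheless stable.

Our assumption on the perturbation is that, for every multi-index $\mu$,
\begin{equation}
\label{W}
|\partial_\phi^\mu W(x,\phi)|\leq C_\mu\langle x\rangle^{-\beta}\ ,\qquad \langle x\rangle:=\sqrt{1+x^2}\ .
\end{equation}
No regularity in $x$ is required. For small $\epsilon$ and arbitrary $n$ we treat $\beta\geq1$, and also $\beta>2-a$. For $n=1$ we treat $\beta>1-a/2$ and every $\epsilon$.

Reducibility on the line has been studied for more than thirty years. For $a>2$ we refer to \cite{Kuk,BG,LY,Bam1,Bam2}, and for $a=2$ to \cite{Com,Wang,GT,Bam1,Bam2,HW}. Systems with shrinking gaps were considered by Howland \cite{How}, who excluded absolutely continuous Floquet spectrum for $|p|^\alpha+v(x,t)$, $0<\alpha<1$, on the circle. Power-law bounds on the growth of the energy were obtained in \cite{BJ,DLS}, and the authors of \cite{DLS} stress that their method does not give bounded energy. For sublinear dispersion on the circle, growth of Sobolev norms is studied in \cite{Mon}, and reducibility is proved in \cite{BBHM} for the linearized gravity water waves. These works use the decay in $|j-j'|$ of the matrix elements of the perturbation. Such decay is absent here: even for $W\in C_c^\infty$, the level $j$ is in general coupled with comparable strength to about $j^{2/(a+2)}$ other levels. To our knowledge, neither reducibility nor pure point Floquet spectrum was known for \eqref{schro} for any $a<2$.

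Let us outline the proof. We do not try to remove all resonances between eigenvalues by a choice of $\omega$. We view the Floquet operator as an operator on the lattice $\Z^n$ of time Fourier modes, where the site $k$ carries a copy of $H_0$ at energy $u=E-\omega\cdot k$. Between decaying weights, the resolvent of $H_0$ at a high energy $u$ is small unless the Bohr--Sommerfeld phase $N(u)$ is close to an integer. The main step is to prove that such singular sites cannot form long chains. Separation of singular sites is a familiar tool for polynomial dispersion laws \cite{Bou98,Bou05}, but $N(u)\sim c_0u^{\rho}$ with an arbitrary real $\rho>1$, and a different argument is needed. We find in every long chain many cubes in the sense of Hilbert \cite{Hil}, and take finite differences of $N$ along their sides. We then run a multiscale analysis in the spirit of \cite{FS,vDK}. Double resonances are removed by varying $\omega$; this idea comes from \cite{Bou05} and was applied to the harmonic oscillator in \cite{Wang}. The conjugation is finally built from the Floquet eigenfunctions.

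Section \ref{stat} contains the statements and Section \ref{proof} the proof. Subsection \ref{unp} deals with $H_0$, Subsection \ref{chains} with chains of singular sites and Subsection \ref{msa} with the multiscale analysis. In Subsection \ref{eig} we localize the eigenfunctions, and in Subsection \ref{end} we construct the conjugation.

\section{Statement of the main results}\label{stat}

The potential $V$ is real, measurable, locally bounded, and smooth for $|x|\geq x_0$. We assume that there are $a\in(0,2)$ and $c_\pm,\nu>0$ such that
\begin{equation}
\label{V}
\left|\partial_x^q\big(V(x)-c_\pm|x|^a\big)\right|\leq C_q|x|^{a-\nu-q}\ ,\qquad \pm x\geq x_0\ ,\quad q\geq0\ .
\end{equation}
After decreasing $\nu$ and adding a constant to $V$, we may suppose that $\nu<\min\{a,1\}$ and $V\geq1$. Let $\lambda_0<\lambda_1<\dots$ be the eigenvalues of $H_0$ and $e_j$ its normalized eigenfunctions. We put $\cH^s:=D(H_0^s)$, with norm $\|H_0^s\cdot\|$.

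The perturbation $W$ is real, and \eqref{W} is understood as $\langle x\rangle^\beta W\in C^\infty(\T^n;L^\infty(\R))$. We fix an integer $s_*\geq1$ such that
\begin{equation}
\label{sstar}
W\in C^\infty\big(\T^n;\cB(\cH^{s_*-1})\big)\ .
\end{equation}

\begin{remark}
The choice $s_*=1$ is always possible. If $V$ is smooth and all the derivatives of $W$ in $(x,\phi)$ are bounded, then $s_*$ is arbitrary, because the norm of $\cH^s$ is then equivalent to $\|\psi\|_{H^{2s}}+\|\langle x\rangle^{as}\psi\|$. The thresholds and the sets of frequencies below do not depend on $s_*$.
\end{remark}

\begin{definition}
\label{red}
Equation \eqref{schro} is called reducible at $\omega$ if there are a strongly continuous family of unitary operators $U(\phi)$ on $L^2(\R)$, $\phi\in\T^n$, and a selfadjoint operator $H_\infty$ with $H_\infty e_j=\lambda_j^\infty e_j$, such that the solutions of \eqref{schro} are the functions
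$$
\psi(t)=U(\omega t)e^{-\ir tH_\infty}\varphi\ ,\qquad\varphi\in L^2(\R)\ ,
$$
and such that, for $0\leq s\leq s_*$,
\begin{itemize}
\item[1.] $\lambda_j^\infty/\lambda_j\to1$ as $j\to\infty$;
\item[2.] $U(\phi)$ and $U(\phi)^{-1}$ are bounded on $\cH^s$, uniformly in $\phi$;
\item[3.] $U\in C^r(\T^n;\cB(\cH^{s+r};\cH^s))$ for every integer $r\geq1$.
\end{itemize}
\end{definition}

We set $\Omega:=[1,2]^n$.

\begin{theorem}
\label{main}
Let $0<a<2$ and $n\geq1$. Assume \eqref{V} and \eqref{W}, with $\beta\geq1$ or $\beta>2-a$. For every $\eta>0$ there is $\epsilon_*>0$ with the following property. If $|\epsilon|\leq\epsilon_*$, there is a closed set $\Omega(\epsilon)\subset\Omega$ with $|\Omega\setminus\Omega(\epsilon)|<\eta$ such that \eqref{schro} is reducible at every $\omega\in\Omega(\epsilon)$.
\end{theorem}

\begin{theorem}
\label{per}
Let $0<a<2$ and $n=1$. Assume \eqref{V} and \eqref{W}, with $\beta>1-a/2$. Then, for every $\epsilon\in\R$, equation \eqref{schro} is reducible at almost every $\omega>0$.
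\end{theorem}

\begin{corollary}
For the frequencies in Theorems \ref{main} and \ref{per}, the Floquet operator $K:=-\ir\omega\cdot\partial_\phi+H(\phi)$ has pure point spectrum. Moreover, all solutions satisfy
$$
C_s^{-1}\|\psi(0)\|_{\cH^s}\leq\|\psi(t)\|_{\cH^s}\leq C_s\|\psi(0)\|_{\cH^s}\ ,\qquad t\in\R\ ,\quad0\leq s\leq s_*\ .
$$
\end{corollary}

\begin{remark}
We do not claim that $U$ is close to the identity in norm, since resonant levels of high energy are allowed to mix. Nor do we claim that the conditions on $\beta$ are optimal.
\end{remark}

\section{Proof}\label{proof}

A rescaling of $t$ and $x$ preserves the form of the assumptions, so in Theorem \ref{per} it is enough to consider $\omega\in[1,2]$. We may also suppose $\beta\leq1$. Define
$$
\rho:=\frac12+\frac1a=p+f\ ,\qquad \sigma:=\frac\beta a+1-\rho=\frac12-\frac{1-\beta}{a}\ ,\qquad w(x):=\langle x\rangle^{-\beta/2}\ ,
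$$
where $p\geq1$ is an integer and $0\leq f<1$. In both theorems $0<\sigma\leq1/2$, and
\begin{equation}
\label{alt}
n=1\ ,\qquad\text{or}\qquad\sigma=\tfrac12\ ,\qquad\text{or}\qquad f<\sigma\ .
\end{equation}
Indeed, if $2-a<\beta<1$, then $p=1$ and $\sigma-f=1-(2-\beta)/a>0$. We write $|k|$ for the maximum norm of a vector and $\dz z:=\dist(z,\Z)$.

\subsection{The unperturbed operator}\label{unp}

The Bohr--Sommerfeld phase is
$$
N(u):=\frac1\pi\int_\R(u-V(x))_+^{1/2}\,dx-\frac12\ .
$$
The following facts are of classical type. We prove them in the form that we need.

\begin{lemma}
\label{wkb}
There are $c_0,\kappa>0$ such that, as $u\to\infty$ and for all $q,j\geq0$,
\begin{gather}
\label{Nsym}
N^{(q)}(u)=(c_0u^\rho)^{(q)}+O(u^{\rho-\kappa-q})\ ,\\
\label{BS}
|N(\lambda_j)-j|\leq C\ ,\qquad\dz{N(\lambda_j)}\leq C\lambda_j^{-1/2}\ ,\\
\label{wej}
\|we_j\|^2\leq C\lambda_j^{1-\rho-\sigma}\log(2\lambda_j)\ .
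\end{gather}
\end{lemma}

\begin{proof}
Let $\kappa:=\nu/a<1/a$ and $X(v):=|\{V<v\}|$. By \eqref{V}, the measure $dX$ on $v>0$ is the sum of three terms: $cv^{1/a-1}dv$; a term $\tilde X(v)dv$, where $\tilde X$ is a symbol of order $1/a-1-\kappa$ vanishing near $0$; and a finite signed measure of bounded support. Integrate $(u-v)_+^{1/2}$ against each of them. The first gives $\pi c_0u^\rho$. The second gives $u^{3/2}\int_0^1(1-s)^{1/2}\tilde X(us)ds$, a symbol of order $\rho-\kappa$. The third gives a symbol of order $1/2<\rho-\kappa$. This proves \eqref{Nsym}.

Let $\lambda=\lambda_j$ be large and let $\psi=e_j$ be real. Define $x_-<0<x_+$ by $V(x_\pm)=\lambda/2$ and put $J:=[x_-,x_+]$, so that $|x_\pm|\simeq\lambda^{1/a}$. Write $V=V_1+V_2$, with $V_1$ smooth and $V_2$ bounded and compactly supported. On $J$ set $P:=\sqrt{\lambda-V_1}\simeq\sqrt\lambda$ and
$$
P^{1/2}\psi=\varrho\sin\vartheta\ ,\qquad P^{-1}(P^{1/2}\psi)'=\varrho\cos\vartheta\ .
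$$
Then $\vartheta'=P(1-Q\sin^2\vartheta)$ and $\varrho'/\varrho=PQ\sin\vartheta\cos\vartheta$, where
$$
Q=V_2P^{-2}-P^{-3/2}(P^{-1/2})''\ ,\qquad|Q|\leq C\lambda^{-1}|V_2|+C\lambda^{-2}\langle x\rangle^{a-2}\ .
$$
Hence $\int_JP|Q|\leq C\lambda^{-1/2}$. It follows that $\varrho$ is constant on $J$ up to a factor $1+o(1)$, and that
\begin{equation}
\label{theta}
\vartheta(x_+)-\vartheta(x_-)=\int_J\sqrt{\lambda-V}\,dx+O(\lambda^{-1/2})\ .
\end{equation}
Since $\vartheta'\simeq\sqrt\lambda$, the bound $\int_J\psi^2\leq1$ gives $\psi^2\leq C\lambda^{-1/a}$ on $J$. Outside $J$ one has $w^2\leq C\lambda^{-\beta/a}$. Together these give \eqref{wej}.

For $x\geq x_+$ put $x=\lambda^{1/a}y$ and $h=\lambda^{-\rho}$. The equation becomes $h^2\psi_{yy}=g\psi$, where $g=\lambda^{-1}V-1$ tends to $c_+y^a-1$, with symbol estimates that are uniform in $\lambda$. In the Langer variables $\zeta\zeta_y^2=g$, $Z=\zeta_y^{1/2}\psi$, it reads
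$$
Z_{\zeta\zeta}=(h^{-2}\zeta+\Psi(\zeta))Z\ ,\qquad|\Psi(\zeta)|\leq C\langle\zeta\rangle^{-2}\ ,
$$
with $C$ independent of $\lambda$. We use \cite[Ch.~11, Theorem 3.1]{Olv}. It states that the decaying solution, suitably normalized, and its derivative differ from ${\rm Ai}(h^{-2/3}\zeta)$ and its derivative by $O(h\int|\Psi||\zeta|^{-1/2}d\zeta)=O(h)$, relative to the usual envelopes of the Airy functions. Let $I_+:=\int_{x_+}^\infty(\lambda-V)_+^{1/2}dx$. By the asymptotics of ${\rm Ai}$, the function $\psi$ has $I_+/\pi+O(1)$ zeros in $[x_+,\infty)$, and $\vartheta(x_+)\equiv-I_+-\pi/4+O(h)$ modulo $\pi$. With the analogous notation on the left, $\psi$ has $I_-/\pi+O(1)$ zeros in $(-\infty,x_-]$, and $\vartheta(x_-)\equiv I_-+\pi/4+O(h)$. Since $e_j$ has $j$ zeros, \eqref{BS} follows from \eqref{theta}.
\end{proof}

In particular $\lambda_j\simeq\langle j\rangle^{1/\rho}$.

\begin{definition}
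A large positive energy $u$ is called singular if $\dz{N(u)}<u^{-\sigma}\log^2u$.
\end{definition}

\begin{lemma}
\label{res}
If $u$ is large and not singular, then
$$
\|(H_0-u)^{-1}\|\leq u^\rho\ ,\qquad\|w(H_0-u)^{-1}w\|\leq C/\log u\ .
$$
If $u<0$, both norms are at most $1/|u|$.
\end{lemma}

\begin{proof}
The last assertion is clear. For $\lambda_j\in[u/2,2u]$, \eqref{Nsym} and \eqref{BS} give
$$
|\lambda_j-u|\geq cu^{1-\rho}|N(\lambda_j)-N(u)|\geq cu^{1-\rho}\max\left\{\tfrac12u^{-\sigma}\log^2u\,,\ |j-N(u)|-C\right\}\ .
$$
This proves the first bound. The second norm is at most $\sum_j\|we_j\|^2/|\lambda_j-u|$. By \eqref{wej}, the terms with $\lambda_j\in[u/2,2u]$ contribute at most
$$
Cu^{-\sigma}\log u\,\big(u^\sigma\log^{-2}u+\log u\big)\ .
$$
A dyadic summation bounds the remaining terms by $Cu^{-\sigma}\log u$.
\end{proof}

\subsection{Chains of singular sites}\label{chains}

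Let $\tau=\tau(n,p)$ be large and let $\delta\in(0,1)$.

\begin{definition}
$\Omega_\gamma$ is the set of $\omega\in\Omega$ such that the following inequalities hold for all $Q\geq1$ and all nonzero $b_i\in\Z^n$ with $|b_i|\leq Q$:
\begin{align}
\label{D1}
\Big|\omega\cdot\sum_{i=1}^rx_ib_i\Big|&\geq\gamma Q^{-\tau}|x|^{1-r-\delta}\ ,&&x\in\Z^r\setminus\{0\}\ ,\quad r=1,2,3\ ,\\
\label{D2}
|x_1(\omega\cdot b_1)^p+x_2(\omega\cdot b_2)^p|&\geq\gamma Q^{-\tau}|x|^{-1-\delta}\ ,&&x\in\Z^2\setminus\{0\}\ ,\\
\label{D3}
\Big\|c_0\,p!\prod_{i=1}^p\omega\cdot b_i\Big\|_{\Z}&\geq\gamma Q^{-\tau}\ .
\end{align}
In \eqref{D1} and \eqref{D2} the $b_i$ are required to be linearly independent.
\end{definition}

\begin{lemma}
The set $\Omega_\gamma$ is closed. If $\tau$ is large enough, independently of $\delta$, then $|\Omega\setminus\Omega_\gamma|\to0$ as $\gamma\to0$.
\end{lemma}

\begin{proof}
All the conditions are closed, and we may take $Q=\max|b_i|$. By discarding a set of measure $O(\gamma_0)$, we may assume that $|\omega\cdot b|\geq\gamma_0|b|^{-n}$ for all $b\neq0$.

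In \eqref{D1}, Cramer's rule gives $|\sum x_ib_i|\geq c|x|Q^{1-r}$. So the inequality fails on a set of measure at most $C\gamma Q^{2-\tau}|x|^{-r-\delta}$.

In \eqref{D2}, some $2\times2$ minor of $(b_1,b_2)$ is a nonzero integer. Hence the distribution of $(z_1,z_2)=(\omega\cdot b_1,\omega\cdot b_2)$ has bounded density, and it is supported in $|z|\leq CQ$. Say $|x_1|\geq|x_2|$. The derivative in $z_1$ has modulus at least $|x|(\gamma_0Q^{-n})^{p-1}$, so the inequality fails on a set of measure at most $C(\gamma_0)\gamma Q^{np-\tau}|x|^{-2-\delta}$.

The product in \eqref{D3} is homogeneous of degree $p$ in $\omega$ and has modulus at least $(\gamma_0Q^{-n})^p$. Integrating along rays, we see that \eqref{D3} fails on a set of measure at most $C(\gamma_0)\gamma Q^{np-\tau}$.

For large $\tau$ all these bounds are summable over $x$ and the $b_i$. Let $\gamma\to0$ and then $\gamma_0\to0$.
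\end{proof}

\begin{proposition}
\label{nochain}
Assume \eqref{alt}. There is $\delta\in(0,\sigma^2/4)$ such that the following holds for every $\gamma>0$, every $\omega\in\Omega_\gamma$ and every $u\geq u(\gamma)$. There is no sequence of $\lceil u^{1-\sigma/2}\rceil$ distinct points $k_1=0,k_2,\dots$ of $\Z^n$ such that $|k_{i+1}-k_i|\leq u^\delta$ and all the energies $u+\omega\cdot k_i$ are singular.
\end{proposition}

\begin{proof}
Suppose that such a chain exists, and put $R:=u^\delta$. We write $X\lap Y$ if $X\leq R^CY$ for large $u$, where $C$ depends only on $n$ and $\rho$. We write $X\approx Y$ if $X\lap Y\lap X$. This notation is used in finitely many steps and $\delta$ is chosen last. Thus a relation $u^c\lap1$, with $c>0$ independent of $\delta$, is a contradiction. Along the chain $u_k:=u+\omega\cdot k=u(1+o(1))$, so that $\dz{N(u_k)}\lap u^{-\sigma}$.

\medskip\noindent\emph{Cubes.}
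A $q$-cube with base $k$ and sides $v_1,\dots,v_q\in\Z^n\setminus\{0\}$ is the family of points $k+\sum\iota_iv_i$, $\iota_i\in\{0,1\}$. The sides need not be independent. For each fixed $q$ there is $\ell_q\lap1$ such that any $\ell_q$ consecutive points of the chain contain a $q$-cube. Indeed, take $\ell_0=1$. The sides of a $q$-cube contained in $\ell_q$ consecutive points can be chosen in at most $(3R\ell_q)^{nq}$ ways. Given more than that many disjoint blocks of $\ell_q$ points, two of them contain cubes with the same sides and different bases. These two form a $(q+1)$-cube.

The sides of such cubes satisfy $|v_i|\lap1$, and hence $|\omega\cdot v_i|\approx1$ by \eqref{D1}. The finite difference of $N$ with steps $\omega\cdot v_1,\dots,\omega\cdot v_q$ is
\begin{equation}
\label{G}
G_{v_1\dots v_q}(z)=\prod_{i=1}^q(\omega\cdot v_i)\int_{[0,1]^q}N^{(q)}\Big(z+\sum_is_i\,\omega\cdot v_i\Big)ds\ ;
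\end{equation}
for $q=0$ it is $N$ itself. At the base $k$ of a cube contained in the chain,
\begin{equation}
\label{Gint}
\dz{G_{v_1\dots v_q}(u_k)}\lap u^{-\sigma}\ .
\end{equation}
The same holds for each face of the cube. We now distinguish four cases, which by \eqref{alt} cover all possibilities.

\medskip\noindent\emph{Case 1: $f=0$.}
Here $N^{(p)}=c_0p!+O(u^{-\kappa})$. For a $p$-cube, \eqref{G} and \eqref{Gint} give
$$
\Big\|c_0p!\prod_i\omega\cdot v_i\Big\|_\Z\lap u^{-\kappa}+u^{-\sigma}\ ,
$$
which contradicts \eqref{D3}.

In the other cases $f>0$. Then $N^{(p)}\approx u^f$ and $N^{(p+1)}\approx u^{f-1}$ on $[u/2,2u]$, and both are positive.

\medskip\noindent\emph{Case 2: $f>1-\sigma$.}
For a $(p+1)$-cube we have $|G_{v_1\dots v_{p+1}}(u_k)|\approx u^{f-1}$. This is less than $1/2$, so \eqref{Gint} gives $u^{f-1}\lap u^{-\sigma}$, a contradiction.

\medskip\noindent\emph{Preparation for Cases 3 and 4.}
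Let $0<f\leq1-\sigma$, and let $D$ be an integer with $\ell_{p+1}\leq D\leq u^{1-f-\sigma/2}$. Divide the first $D$ points of the chain into consecutive blocks of $\ell_{p+1}$ points, dropping a remainder, and choose a $(p+1)$-cube in each block. Let $v_1,\dots,v_{p+1}$ be the most frequent list of sides, and let $\cA$ be the set of the corresponding bases. Then $\#\cA\gap D$. For $k,k'\in\cA$, \eqref{G} gives
$$
|G_{v_1\dots v_p}(u_k)-G_{v_1\dots v_p}(u_{k'})|\approx u^{f-1}|\omega\cdot(k-k')|\lap u^{-\sigma/2}\ .
$$
The left side is therefore equal to its distance from $\Z$, and \eqref{Gint} yields
\begin{equation}
\label{strip}
|\omega\cdot(k-k')|\lap u^{1-f-\sigma}\ ,\qquad k,k'\in\cA\ .
\end{equation}

\medskip\noindent\emph{Case 3: $0<f\leq1-\sigma$, and $n=1$ or $f<\sigma$.}
Take $D=\lfloor u^{1-f-\sigma/2}\rfloor$. We claim that all the chosen cubes lie on one line, whose primitive direction $e\in\Z^n$ satisfies $|e|\lap1$. Granted this, two points of $\cA$ satisfy
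$$
|\omega\cdot(k-k')|\geq(\#\cA-1)|\omega\cdot e|\gap D\ ,
$$
which contradicts \eqref{strip}.

The claim is trivial if $n=1$, so let $f<\sigma$. It is enough to consider two consecutive cubes, with bases $k$ and $k'$. Put $t:=N^{(p)}(u_k)\approx u^f$. Call a real number $z$ \emph{admissible} if $|z|\lap1$ and $\dz{tz}\lap u^{-\sigma}$. Since $u^{f-1}\leq u^{-\sigma}$, \eqref{G} and \eqref{Gint} show that the product of the numbers $\omega\cdot v_i$ over any $p$ sides of either cube is admissible.

Let $z,z'$ be admissible, with $|z|\approx1$, and let $m,m'$ be the integers nearest to $tz,tz'$. Then $m\neq0$, $|m|+|m'|\lap u^f$, and
$$
|m'z-mz'|=|(tz-m)z'-(tz'-m')z|\lap u^{-\sigma}\ .
$$
Now let $b,b'\in\Z^n$ be independent, with $|b|,|b'|\lap1$. The following two situations are impossible:
\begin{itemize}
\item[(a)] $z=P\,\omega\cdot b$ and $z'=P\,\omega\cdot b'$, with $|P|\approx1$;
\item[(b)] $z=X(\omega\cdot b)^p$ and $z'=X'(\omega\cdot b')^p$, with nonzero integers $X,X'$ of modulus $\lap1$.
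\end{itemize}
Indeed, \eqref{D1} or \eqref{D2} would give $|m'z-mz'|\gap u^{-f}$, whereas $f<\sigma$.

Applying (a) to two $p$-faces of the same cube, we see that all the sides of that cube are parallel. By (b), the two cubes have the same direction. So their sides are $x_ie$ and $x'_ie$, with $e$ primitive and $x_i,x_i'$ nonzero integers.

It remains to see that the two cubes lie on the same line. Consider the faces based at $k$ and $k'$ and spanned by the first $p-1$ sides. Let $c,c'\in\frac12\Z^n$ be their centres, and let $g,g'$ be the corresponding values of \eqref{G}. Put $X=x_1\cdots x_{p-1}$, $X'=x_1'\cdots x'_{p-1}$ and $P=(\omega\cdot e)^{p-1}$. By Taylor's formula, up to errors $\lap u^{f-1}$,
$$
g=XP\left[N^{(p-1)}(u_k)+t\,\omega\cdot(c-k)\right]\ ,\qquad g'=X'P\left[N^{(p-1)}(u_k)+t\,\omega\cdot(c'-k)\right]\ .
$$
Forming $2(Xg'-X'g)$ and using \eqref{Gint}, we find that $P\,\omega\cdot b$ is admissible, where $b:=2XX'(c'-c)\in\Z^n$. The number $P\,\omega\cdot(Xx_pe)$ is admissible too. By (a), $b\in\R e$, and the claim follows.

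\medskip\noindent\emph{Case 4: $f=\sigma=1/2$ and $n\geq2$.}
Take $D=\lfloor R^{C_*}\rfloor$, where $C_*=C_*(n,\rho)$ is a large constant chosen before $\delta$. The exponents implicit in $\lap$ below do not depend on $C_*$.

By \eqref{strip}, $|\omega\cdot c|\lap1$ for every $c\in\cA-\cA$. Let $G:=G_{v_1\dots v_{p-1}}$ and $t:=G'(u_{k_*})$ for some $k_*\in\cA$. Then $|t|\approx u^{1/2}$ and $|G''|\lap u^{-1/2}$. Taylor's formula and \eqref{Gint} give, for $c\in\cA-\cA$,
\begin{equation}
\label{me}
t\,\omega\cdot c=m(c)+\xi(c)\ ,\qquad m(c)\in\Z\ ,\quad|m(c)|\lap u^{1/2}\ ,\quad|\xi(c)|\lap u^{-1/2}\ .
\end{equation}

For every $\ell\leq D$, some $\ell$ consecutive points of the chain contain $\gap\ell$ points of $\cA$. Taking for $\ell$ a fixed power of $R$, we find a nonzero $b\in\cA-\cA$ with $|b|\lap1$. By \eqref{strip} and \eqref{D1}, a line parallel to $b$ contains $\lap1$ points of $\cA$. So a larger fixed power of $R$ gives $b'\in\cA-\cA$, independent of $b$, with $|b'|\lap1$.

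Let $c\in\cA-\cA$ be arbitrary, so that $|c|\leq DR$. Suppose that $b,b',c$ are independent. By the pigeonhole principle there is $x\in\Z^3\setminus\{0\}$ with
$$
x_1m(b)+x_2m(b')+x_3m(c)=0\ ,\qquad|x|\lap u^{1/4}\ .
$$
Then \eqref{me} gives $|\omega\cdot(x_1b+x_2b'+x_3c)|\lap u^{-3/4}$. By \eqref{D1} with $r=3$, the same quantity is $\gap D^{-\tau}u^{-1/2}$. This is impossible for small $\delta$.

Hence $qc=xb+x'b'$ for some integers with $1\leq q\lap1$ and $|x|,|x'|\lap D$. The number $q\xi(c)-x\xi(b)-x'\xi(b')$ is an integer of modulus $\lap Du^{-1/2}$, so it vanishes. Thus $(x,x')$ solves the system
$$
x\,\omega\cdot b+x'\,\omega\cdot b'=q\,\omega\cdot c\ ,\qquad x\,\xi(b)+x'\,\xi(b')=q\,\xi(c)\ .
$$
Its determinant equals $m(b)\,\omega\cdot b'-m(b')\,\omega\cdot b$. Since $m(b)\neq0$, this has modulus $\gap u^{-1/2}$, by \eqref{D1} with $r=2$. Cramer's rule gives $|x|,|x'|\lap1$, and so $|c|\lap1$. We conclude that $D\lap\#\cA\lap1$, which is false for large $C_*$.
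\end{proof}

From now on $\delta$ is fixed.

\subsection{Multiscale analysis}\label{msa}

After Fourier expansion in $\phi$, the Floquet operator acts on $\ell^2(\Z^n;L^2(\R))$ by
$$
(K\psi)_k=(H_0+\omega\cdot k)\psi_k+\epsilon\sum_lW_{k-l}\psi_l\ .
$$
We use the same formula for any sequence $\psi_k\in\cH^1$ with $\|\psi_k\|$ polynomially bounded. The translation $\psi\mapsto\psi_{\cdot+k}$ transforms $K-u$ into $K-(u-\omega\cdot k)$. Fix $\bar\epsilon\geq1$, let $|\epsilon|\leq\bar\epsilon$, and put
$$
d_k:=\|\langle x\rangle^\beta W_k\|_{L^\infty}\ ,\qquad T_0:=\bar\epsilon\sum_kd_k\ ,\qquad T(r):=\bar\epsilon\sum_{|k|>r}d_k\ ,\qquad y_k:=\|w\psi_k\|\ .
$$
Then $T(r)=O(r^{-\infty})$ and $\|W_{k-l}\psi_l\|\leq d_{k-l}y_l$. Let $\Lambda_L:=\{k:|k|\leq L\}$, and let $K_L$ be the compression of $K$ to $\Lambda_L$. We fix the parameters
\begin{gather*}
\alpha:=1+\frac\sigma4\ ,\qquad\alpha':=1+\frac\sigma2\ ,\qquad A:=4n+3\rho\ ,\qquad M:=\frac{\alpha(A+n)}{\alpha-1}\ ,\\
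L_i:=2^{\alpha^i}\ ,\qquad q_L:=\lceil\log^2L\rceil\ ,\qquad\varepsilon_L:=L^M\big(2^{-q_L}+T(L^{\delta/4})\big)\ .
\end{gather*}
Note that $M=A+n+M/\alpha$ and $\varepsilon_L=O(L^{-\infty})$. Below, ``$L$ large'' may depend on $\gamma$ and $\bar\epsilon$, but not on $\epsilon$, $u$ or $\omega\in\Omega_\gamma$.

\begin{definition}
\label{good}
An energy $u\in\R$ is $L$-resonant if $\dist(u,{\rm spec}\,K_L)<L^{-A}$. It is $L$-good if every $\psi$ supported in $\Lambda_{2L}$ satisfies
$$
\|\psi_0\|\leq\varepsilon_LY+L^MF\ ,\qquad\text{where}\quad Y:=\max_ky_k\ ,\quad F:=\max_{|k|\leq L}\|((K-u)\psi)_k\|\ .
$$
\end{definition}

Suppose that $u-\omega\cdot k$ is $L$-good and that $\psi$ is polynomially bounded. Applying the definition to the restriction of $\psi$ to $k+\Lambda_{2L}$, we get
\begin{equation}
\label{loc}
\|\psi_k\|\leq\varepsilon_L\max_{|l-k|\leq2L}y_l+L^M\max_{|l-k|\leq L}\Big(\|((K-u)\psi)_l\|+\bar\epsilon\sum_{|l'-k|>2L}d_{l-l'}y_{l'}\Big)\ .
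\end{equation}

\begin{lemma}
\label{double}
For $L=L_i$ large there is a relatively open set $\cR_i\subset\Omega$, with $|\cR_i|\leq C/L$, having the following property. If $\omega\notin\cR_i$, $u\leq L^{\alpha'}$ and $3L\leq|k|\leq3L^\alpha$, then $u$ and $u-\omega\cdot k$ are not both $L$-resonant.
\end{lemma}

\begin{proof}
Let $\mu_1(\omega)\leq\mu_2(\omega)\leq\dots$ be the eigenvalues of $K_L$. By the min-max principle, each of them is $L$-Lipschitz in each coordinate of $\omega$. Since $K_L\geq H_0-2nL-T_0$, those not exceeding $2L^{\alpha'}$ have index at most $J_L:=CL^{n+\rho\alpha'}$. Let $\cR_i$ be the set where
$$
|\mu_j(\omega)-\mu_{j'}(\omega)-\omega\cdot k|<2L^{-A}
$$
for some $j,j'\leq J_L$ and some $k$ with $3L\leq|k|\leq3L^\alpha$. This set contains all the frequencies to be excluded.

Choose a coordinate in which $k$ attains its norm. As a function of the corresponding coordinate of $\omega$, the expression inside the modulus is monotone, with slope at least $L$ in absolute value. Thus $|\cR_i|\leq CJ_L^2L^{\alpha n-A-1}\leq C/L$.
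\end{proof}

The next lemma serves both to start and to continue the induction. Given $L$, $u$ and $r$ with $L^{\delta/4}\leq r\leq L^{1/\alpha}$, put
$$
\Gamma:=L^{M/\alpha}\ ,\qquad b:=2r(q_L+2)=o(L)\ .
$$
We call a site $k\in\Lambda_{L/2}$ \emph{contracting} if every $\psi$ supported in $\Lambda_{2L}$ satisfies, with $Y$ and $F$ as in Definition \ref{good},
\begin{equation}
\label{contr}
y_k\leq\tfrac12\max_{|l-k|\leq2r}y_l+\Gamma\big(F+T(r)Y\big)\ .
\end{equation}
A \emph{bad path} is a sequence $0=k_0,k_1,\dots,k_J$ such that $|k_{i+1}-k_i|\leq2b$ and $k_1,\dots,k_J$ are non-contracting sites of $\Lambda_{L/2}$.

\begin{lemma}
\label{one}
Let $L$ be large. If $u$ is not $L$-resonant and no bad path leaves $\Lambda_{L/4}$, then $u$ is $L$-good.
\end{lemma}

\begin{proof}
Let $S\subset\Lambda_{L/4}$ be the set of points of all bad paths, including $0$. For $1\leq i\leq q_L+1$ define
$$
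\cC_i:=\{k:|\dist(k,S)-b|\leq2ri\}\ ,\qquad Y_i:=\max_{\cC_i}y_k\ .
$$
A point of $\cC_i$ lies in $\Lambda_{L/2}\setminus S$ and is at distance less than $2b$ from $S$. So it is contracting. Therefore $Y_i\leq\frac12Y_{i+1}+\Gamma(F+T(r)Y)$ for $i\leq q_L$, and
$$
Y_1\leq2^{-q_L}Y+2\Gamma\big(F+T(r)Y\big)\ .
$$
Let $\chi$ be the indicator function of $\{k:\dist(k,S)\leq b\}\subset\Lambda_L$. Then
\begin{equation}
\label{comm}
((K-u)\chi\psi)_k=\chi(k)((K-u)\psi)_k+\epsilon\sum_l(\chi(l)-\chi(k))W_{k-l}\psi_l\ .
\end{equation}
If $\chi(l)\neq\chi(k)$ and $|k-l|\leq2r$, then $l\in\cC_1$. Hence \eqref{comm} has norm at most $F+T_0Y_1+T(r)Y$. Since $\|(K_L-u)^{-1}\|\leq L^A$, we obtain
$$
\|\psi_0\|\leq L^A(2L+1)^{n/2}\big(F+T_0Y_1+T(r)Y\big)\leq L^{A+n}\Gamma\Big(F+\big(2^{-q_L}+T(r)\big)Y\Big)\ .
$$
The right side is at most $L^MF+\varepsilon_LY$.
\end{proof}

\begin{proposition}
\label{induction}
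Let $i_0$ be large, depending on $\gamma$ and $\bar\epsilon$, and let
\begin{equation}
\label{Om}
\omega\in\Omega_\gamma\setminus\bigcup_{i\geq i_0}\cR_i\ .
\end{equation}
If $n\geq2$, assume also that $|\epsilon|$ is small enough, depending on $i_0$. Then, for all $i\geq i_0$, every $u\leq L_i^{\alpha'}$ which is not $L_i$-resonant is $L_i$-good.
\end{proposition}

\begin{proof}
We argue by induction on $i$. Write $L=L_i$ and, from now on, $u_k:=u-\omega\cdot k$.

\medskip\noindent\emph{Suppose that $n=1$ or $u\geq4nL$.}
Take $r=L^{\delta/4}$, so that $2b\leq L^{\delta/2}$. Let $k\in\Lambda_{L/2}$ be such that $|u_k|\geq L/20$ and $u_k$ is negative or not singular. Since $u_k\leq2L^{\alpha'}$, the identity
$$
\psi_k=(H_0-u_k)^{-1}\Big(((K-u)\psi)_k-\epsilon\sum_lW_{k-l}\psi_l\Big)
$$
and Lemma \ref{res} give
$$
y_k\leq L^{2\rho}F+\frac C{\log L}\Big(T_0\max_{|l-k|\leq2r}y_l+T(r)Y\Big)\ .
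$$
So $k$ is contracting.

Assume that a bad path leaves $\Lambda_{L/4}$. After removing loops, its points are distinct. We claim that it has at least $L^{1-\delta}$ consecutive non-contracting points with $|u_k|\geq L/20$. If $u\geq4nL$, this is clear, because $u_k\geq3nL$ on $\Lambda_{L/2}$. If $n=1$, the sites with $|u_k|<L/20$ lie in an interval of length at most $L/10$, and the path has to cross an interval of length $L/20$ disjoint from it. This proves the claim.

All these points have singular energies. The energy $\tilde u$ of the first one lies in $[L/20,2L^{\alpha'}]$. Hence
$$
\tilde u^\delta\geq2b\ ,\qquad\lceil\tilde u^{1-\sigma/2}\rceil\leq3L^{1-\sigma^2/4}<L^{1-\delta}\ .
$$
After a translation and the reflection $k\mapsto-k$, this contradicts Proposition \ref{nochain}. So Lemma \ref{one} applies.

\medskip\noindent\emph{Suppose that $n\geq2$, $u<4nL$ and $i=i_0$.}
Use \eqref{comm} with $\chi$ the indicator function of $\{0\}$. It gives
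$$
\|\psi_0\|\leq L^A\Big(F+2|\epsilon|Y\sum_kd_k\Big)\ ,
$$
so $u$ is $L$-good if $|\epsilon|$ is small.

\medskip\noindent\emph{Suppose that $n\geq2$, $u<4nL$ and $i>i_0$.}
Take $r=L_{i-1}=L^{1/\alpha}$, so that $\Gamma=r^M$. For $k\in\Lambda_{L/2}$ we have $u_k\leq5nL\leq r^{\alpha'}$. If $u_k$ is not $r$-resonant, then it is $r$-good by the inductive hypothesis. Since $\varepsilon_r\leq1/2$, \eqref{loc} then implies \eqref{contr}. Thus all non-contracting sites have $r$-resonant energies. By Lemma \ref{double}, their mutual distances are less than $3r$. A bad path therefore stays within distance $2b+3r<L/4$ of the origin, and Lemma \ref{one} applies again.
\end{proof}

For Theorem \ref{main}, take $\bar\epsilon=1$ and let $\Omega(\epsilon)$ be the closed set in \eqref{Om}. Its complement has measure less than $\eta$ if $\gamma$ is small and $i_0$ is large, and $i_0$ then determines $\epsilon_*$. For Theorem \ref{per}, take $\bar\epsilon=\max\{1,|\epsilon|\}$. Almost every $\omega\in[1,2]$ satisfies \eqref{Om} for some $\gamma$ and some large $i_0$. It remains to prove reducibility under the hypotheses of Proposition \ref{induction}, which we assume from now on.

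\subsection{Localization of the Floquet eigenfunctions}\label{eig}

We call an eigenfunction $\psi$ of $K$ \emph{centred} if $\|\psi_k\|$ is maximal at $k=0$. Put $\theta:=\alpha/\alpha'<1$.

\begin{proposition}
\label{pp}
The operator $K$ has pure point spectrum. Every normalized centred eigenfunction, with eigenvalue $E$, satisfies
\begin{equation}
\label{decay}
\|\psi_k\|\leq C_m|k|^{-m}\qquad\text{for }|k|\geq C\langle E\rangle^\theta\text{ and all }m\geq0\ ,
\end{equation}
with constants independent of $\psi$ and $E$.
\end{proposition}

\begin{proof}
Let $\psi\neq0$ be a polynomially bounded solution of $(K-E)\psi=0$. After a translation, $\psi_0\neq0$. The right side of \eqref{loc}, with $u=E$, is $O(L^{-\infty})$ uniformly in $|k|\leq3L^\alpha$. Taking $k=0$ and using Proposition \ref{induction}, we see that $E$ is $L_i$-resonant for all large $i$. For such $i$ and $3L_i\leq|k|\leq3L_{i+1}$, the energy $E-\omega\cdot k$ is not $L_i$-resonant, by Lemma \ref{double}. It is at most $L_i^{\alpha'}$, so it is $L_i$-good. By \eqref{loc}, $\|\psi_k\|=O(|k|^{-\infty})$. Thus $\psi$ is an eigenfunction.

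Now let $\psi$ be normalized and centred. The right side of \eqref{loc} is then at most $2\varepsilon_L\|\psi_0\|$, and $2\varepsilon_{L_i}<1$ for $i\geq i_0$. So the preceding argument works for every $i\geq i_0$ such that $E\leq L_i^{\alpha'}/2$. It gives
$$
\|\psi_k\|\leq2\varepsilon_{L_i}\ ,\qquad3L_i\leq|k|\leq3L_{i+1}\ .
$$
The first such scale is either $L_{i_0}$ or at most $(2E)^{\alpha/\alpha'}$. This proves \eqref{decay}.

To get pure point spectrum we use the generalized eigenfunction expansion \cite{PSW,KKS}, in the following form. Let $S$ be a bounded, positive, injective operator such that $S\mathbf 1_I(K)$ is Hilbert--Schmidt for every bounded interval $I$. Fix a countable set of vectors $g\in D(K)$ with $g,Kg\in{\rm Ran}\,S$. Then, for spectrally almost every $E$, there is $\xi\neq0$ such that $\langle\xi,S^{-1}(K-E)g\rangle=0$ for all these $g$.

We take $S=S_1^h$, where $S_1:=\langle k\rangle^{-n-2}$ and $h$ is an integer with $2h>\rho$. Let $K^0$ be the operator $K$ with $\epsilon=0$, and let $z$ be imaginary with $|z|$ large. Since $|\lambda_j+\omega\cdot k-z|\geq c\lambda_j/\langle k\rangle$, the operator $S_1(K^0-z)^{-1}$ lies in the Schatten class of order $2h$. The perturbation remains bounded after conjugation by $S_1^i$. By a Neumann series, the operators $S_1^{i+1}(K-z)^{-1}S_1^{-i}$, $0\leq i<h$, lie in the same Schatten class. Their product, in decreasing order of $i$, is $S(K-z)^{-h}$, which is therefore Hilbert--Schmidt.

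As vectors $g$ we take the $e_j$ placed at a single site $k$. Then $\psi=S^{-1}\xi$ is a polynomially bounded solution of $(K-E)\psi=0$. By the first paragraph, spectrally almost every $E$ is an eigenvalue.
\end{proof}

\subsection{Construction of the conjugation}\label{end}

Multiplication by $e^{\ir k\cdot\phi}$ maps the eigenspace of $K$ with eigenvalue $E$ onto the one with eigenvalue $E+\omega\cdot k$. Choose one eigenvalue in each class modulo $\omega\cdot\Z^n$, and an orthonormal basis of its eigenspace. Multiply each basis vector by an exponential so as to make it centred. Since $\omega$ is rationally independent, we obtain centred eigenfunctions $\psi^{(j)}$, with eigenvalues $E_j$, such that the functions $e^{\ir k\cdot\phi}\psi^{(j)}(\phi)$ form an orthonormal basis of $L^2(\T^n;L^2(\R))$. Here $\T^n$ carries the normalized measure.

The $\psi^{(j)}$ are smooth in $\phi$. Computing the Fourier coefficients of their scalar products, we get
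\begin{equation}
\label{on}
\langle\psi^{(j)}(\phi),\psi^{(j')}(\phi)\rangle=\delta_{jj'}\qquad\text{for all }\phi\in\T^n\ .
\end{equation}
The eigenvalue equation and \eqref{decay} give
$$
\int_{\T^n}\langle\psi^{(j)}(\phi),H_0\psi^{(j)}(\phi)\rangle\,d\phi=E_j+O(\langle E_j\rangle^\theta)\ .
$$
So the $E_j$ are bounded from below. If $J$ of them are at most $E$, then \eqref{on} and the min-max principle give $\lambda_0+\dots+\lambda_{J-1}\leq CJ\langle E\rangle$. Hence
\begin{equation}
\label{count}
\#\{j:E_j\leq E\}\leq C\langle E\rangle^\rho\ .
\end{equation}
There are infinitely many $\psi^{(j)}$, since otherwise \eqref{on} and Parseval's identity would make the identity of $L^2(\R)$ an average of projections of fixed finite rank. We label the $E_j$ increasingly by $j\geq0$ and define
$$
U(\phi)e_j:=\psi^{(j)}(\phi)\ ,\qquad H_\infty e_j:=E_je_j\ .
$$
By \eqref{on}, $U(\phi)$ is a strongly continuous family of isometries. Let $\Pi_q$ be the projection on the span of the $e_j$ with $2^q\leq\langle E_j\rangle<2^{q+1}$, and put $U_q:=U\Pi_q$.

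\begin{lemma}
For $0\leq s\leq s_*$, for integers $1\leq i\leq s_*$ and for all multi-indices $\mu$, one has, uniformly in $\phi$ and $q$,
\begin{align}
\label{Uq}
\|H_0^s\partial_\phi^\mu U_q\|&\leq C_\mu2^{(s+\theta|\mu|)q}\ ,\\
\label{int}
\|H_0^iU_q-U_qH_\infty^i\|&\leq C2^{(i-1+\theta)q}\ .
\end{align}
\end{lemma}

\begin{proof}
By \eqref{decay} and \eqref{count}, the Fourier coefficients of $U_q$ with $|k|\geq C2^{\theta q}$ have norm $O(|k|^{-\infty})$, uniformly in $q$. So $U_q$ is a trigonometric polynomial of degree at most $C2^{\theta q}$, plus a remainder whose derivatives are bounded uniformly in $q$. Since $\|U_q(\phi)\|\leq1$, Bernstein's inequality gives \eqref{Uq} for $s=0$.

The eigenvalue equation reads
\begin{equation}
\label{eq}
H_0U_q=U_qH_\infty+\ir\omega\cdot\partial_\phi U_q-\epsilon WU_q\ .
\end{equation}
By \eqref{sstar} and interpolation, $W$ and its derivatives in $\phi$ are bounded on $\cH^s$ for $0\leq s\leq s_*-1$. Differentiating \eqref{eq}, we obtain \eqref{Uq} for integer $s$ by induction, and for the other $s$ by interpolation. Finally, \eqref{eq} and \eqref{Uq} give
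$$
\|H_0^iU_q-H_0^{i-1}U_qH_\infty\|\leq C2^{(i-1+\theta)q}\ ,
$$
and \eqref{int} follows by a telescoping sum.
\end{proof}

\begin{proof}[End of the proof of Theorems \ref{main} and \ref{per}]
Let $g\in\cH^1$. Taking adjoints in \eqref{int} with $i=1$, we find $\|U_q^*g\|\leq C2^{(\theta-1)q}\|g\|_{\cH^1}$. Therefore
$$
\|U(\phi)^*g\|^2=\sum_q\|U_q(\phi)^*g\|^2
$$
is continuous in $\phi$. It is at most $\|g\|^2$, and its average equals $\|g\|^2$ by Parseval's identity in $L^2(\T^n;L^2(\R))$. So it equals $\|g\|^2$ for every $\phi$, and $U(\phi)$ is unitary.

Sum \eqref{int} over $q$. For every finite linear combination $\varphi$ of the $e_j$ we get
\begin{equation}
\label{KR}
\|H_0^iU\varphi-UH_\infty^i\varphi\|\leq C\|\langle H_\infty\rangle^{i-(1-\theta)/2}\varphi\|\ ,\qquad1\leq i\leq s_*\ .
\end{equation}
Thus $U^*H_0^iU$ is a perturbation of $H_\infty^i$ with relative bound zero, uniformly in $\phi$. By the Kato--Rellich theorem, the two operators have the same domain, and their graph norms are uniformly equivalent. For $i=1$, \eqref{KR} and the min-max principle for singular values give $E_j/\lambda_j\to1$. This is item 1 of Definition \ref{red}, with $\lambda_j^\infty=E_j$.

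It follows that $D(H_\infty^i)=\cH^i$, and item 2 holds for integer $s$. For the other values of $s$ it follows by interpolation. For $|\mu|\leq r$, \eqref{Uq} gives
$$
\|\partial_\phi^\mu U_q\|_{\cB(\cH^{s+r};\cH^s)}\leq C2^{-(1-\theta)rq}\ .
$$
This is summable in $q$ when $r\geq1$, which proves item 3.

Finally, by \eqref{eq}, the function $U(\omega t)e^{-\ir tH_\infty}\varphi$ solves \eqref{schro} when $\varphi=e_j$. By unitarity and density, $U(\omega t)e^{-\ir tH_\infty}U(0)^{-1}$ is the propagator of \eqref{schro}.
\end{proof}

The corollary follows from Proposition \ref{pp} and item 2 of Definition \ref{red}.

\end{document}
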